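\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\n}{\mathbf n}
\newcommand{\HH}{\mathsf H}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ric}{Ric}

\title[Degeneracy of higher multiplicity limits]{The order of degeneracy of higher multiplicity limits of free boundary minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that embedded free boundary minimal hypersurfaces of dimension $2\leq n\leq 6$, with bounded area and Morse index, converge with multiplicity at least two. The limit is known to carry a positive Jacobi field. We prove that area is degenerate in the direction of this field either to infinite order or to order exactly $n$, and that only the first case occurs when $n=2$. The limit may touch the ambient boundary. As a consequence, in closed real analytic manifolds of dimension $3$, $4$ or $6$, bounds on area and index imply a bound on curvature.
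\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
Let $(M^{n+1},\partial M,g)$, $n\geq 2$, be a compact Riemannian manifold whose boundary may be empty. We study embedded free boundary minimal hypersurfaces in $M$, and we allow their interiors to touch $\partial M$. Those with area at most $\Lambda$ and Morse index at most $I$ form the space $\mc M(\Lambda,I)$ (see \S\ref{sec:pre}).

For $3\leq n+1\leq 7$, every sequence in $\mc M(\Lambda,I)$ has a subsequence that converges smoothly away from finitely many points, possibly with multiplicity. This is due to Sharp \cite{Sh} for closed manifolds, to Ambrozio--Carlotto--Sharp \cite{ACS} for properly embedded hypersurfaces, and to Guang--Wang--Zhou \cite{GWZ} in general. Earlier compactness theorems include \cite{CS,FL,GLZ}. When the multiplicity is at least two, the limit has a positive Jacobi field. The case in which the limit touches $\partial M$ is the main theorem of Wang \cite{W}. In particular, higher multiplicity does not occur for bumpy metrics.

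A Jacobi field only records the vanishing of the second variation. We determine how many further variations must vanish. A connected, two-sided, stable $\Sigma$ is the central leaf of a foliation $\{\Sigma(s)\}_{|s|<\delta}$ by free boundary hypersurfaces of constant mean curvature (Lemma \ref{lem:foliation}). Its \emph{order} is
\[
\ord(\Sigma)=\text{the order of vanishing of }\area(\Sigma(s))-\area(\Sigma)\text{ at }s=0 .
\]
Thus $\ord(\Sigma)\in\{2,3,\dots,\infty\}$. The existence of a positive Jacobi field is equivalent to $\ord(\Sigma)\geq 3$, and this is the conclusion of \cite{W}.

\begin{theorem}\label{thm:main}
Let $3\leq n+1\leq 7$. Suppose that $\Sigma_k\in\mc M(\Lambda,I)$ converges to a connected two-sided $\Sigma$ with multiplicity $m\geq 2$. Then $\Sigma$ is stable, and
\[
\text{either}\quad\ord(\Sigma)=\infty\quad\text{or}\quad\ord(\Sigma)=n\geq 3 .
\]
Moreover:
\begin{enumerate}
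\item if $\Sigma$ is properly embedded and has finite order, then $n\in\{4,6\}$ and $\area(\Sigma(s))$ has a strict local maximum at $s=0$;
\item if $n\geq 3$, then $\Sigma$ touches $\partial M$ from at most one side.
\end{enumerate}
If $\Sigma$ is one-sided, these conclusions hold for its two-sided double cover.
\end{theorem}

The upper bound for a finite order needs no assumption on the index or the dimension.

\begin{theorem}\label{thm:noindex}
Let $n\geq2$, and let $\Sigma$ be a connected, two-sided, stable free boundary minimal hypersurface. Suppose that $\Sigma$ is a Hausdorff limit of connected free boundary minimal hypersurfaces $\Sigma_k\neq\Sigma$ with bounded area.
\begin{enumerate}
\item If $n=2$, then $\ord(\Sigma)=\infty$.
\item If $n\geq 3$ and $\Sigma$ touches $\partial M$ from at most one side, then $\ord(\Sigma)\leq n$ or $\ord(\Sigma)=\infty$.
\end{enumerate}
\end{theorem}

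For an analytic metric, infinite order means that all the leaves are minimal. This gives compactness with no genericity assumption and no assumption on the ambient curvature.

\begin{corollary}\label{cor:analytic}
Let $(M,\partial M,g)$ be real analytic.
\begin{enumerate}
\item Suppose that $n+1\in\{3,4,6\}$ and that $\partial M$ is empty or strictly mean convex. Then the second fundamental forms of the elements of $\mc M(\Lambda,I)$ are uniformly bounded, and their areas form a finite set.
\item Suppose that $n+1=3$, with no condition on $\partial M$. If connected elements of $\mc M(\Lambda,I)$ converge to a two-sided limit, then the multiplicity is one.
\end{enumerate}
\end{corollary}

For properly embedded limits, every order allowed by Theorem \ref{thm:main} occurs. The same examples show that Corollary \ref{cor:analytic} is false for smooth metrics.

\begin{theorem}\label{thm:examples}
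Let $X^n$ be a compact connected manifold, with or without boundary, and $2\leq n\leq 6$. There is a smooth metric on $X\times S^1$ in which $\Sigma=X\times\{0\}$ has infinite order and is the multiplicity two limit of connected elements of some $\mc M(\Lambda,I)$ with unbounded curvature. If $n\in\{4,6\}$, there is also such a metric with $\ord(\Sigma)=n$.
\end{theorem}

\begin{remark}
Since \cite{W}, the touching phenomenon has been studied further in min-max theory \cite{SWZ}, and compactness in the stable case has been extended to all dimensions \cite{BLPS}. The necks that form under an index bound are described in \cite{CKM,BS,ABCS}. Song \cite[Appendix A]{So} sorts degenerate stable hypersurfaces by the behavior of area along a foliation.

The result closest to ours is due to Wang--Zhou \cite{WZ}. They consider explicit spheres of revolution whose equator has order $2n$. They exclude doublings of the equator with index at most two and area at most twice that of the equator, by comparing the area of a catenoidal neck with the area lost along the foliation. That comparison is a precursor of Theorem \ref{thm:noindex}. Balancing a neck against the force on the sheets is also a basic principle of Kapouleas's doubling constructions \cite{Ka}. To our knowledge, Theorems \ref{thm:main} and \ref{thm:noindex} and Corollary \ref{cor:analytic} are new even when $\partial M=\emptyset$.

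We do not decide whether $\ord(\Sigma)=n$ occurs for $n\in\{3,5\}$ when $\Sigma$ touches $\partial M$. Nor do we decide whether Corollary \ref{cor:analytic}(1) holds in dimensions $5$ and $7$.
\end{remark}

\subsection{The energy of the height function}\label{subsec:energy}
We regard the parameter $s$ of the foliation as a function on $\Sigma_k$. Let $h$ be the maximum of $|s|$, let $E$ be the Dirichlet energy of $s$, and let $\ell=\ord(\Sigma)<\infty$. The Sobolev inequality shows that a connected hypersurface needs energy at least $ch^n$ to cross a slab of width $h/2$ when $n\geq3$, and at least $ch^{2+\epsilon}$ when $n=2$. If $\Sigma$ touches $\partial M$ from at most one side, the first variation formula gives $E\leq Ch^\ell$. Together these bound $\ell$ from above.

Touching from both sides is harder. Small boundary components of $\Sigma_k$ can then pull it up at one place and down at another, so their total flux is not controlled by the mean curvature of the leaves. We exclude this by a barrier when $n\geq3$, and by the positivity of the Green energy of the flux when $n=2$. Neither argument uses the main theorem of \cite{W}, which is therefore reproved along the way.

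\subsection{Outline of the proof of Theorem \ref{thm:main}}
For $n=2$ the theorem follows from Theorem \ref{thm:noindex}. For $n\geq3$ we divide the sheets of $\Sigma_k$ by their height $\lambda$ away from the necks, and show that they converge to constants. Each touching point imposes a sign on all these constants, so only one side can touch.

It remains to prove $\ell\geq n$. Two disjoint sheets make $\Sigma_k$ almost stable outside a bounded number of balls of radius $Ch$. These balls have capacity at most $Ch^{n-2}$, while the leaves at height $\lambda$ are unstable by an amount $\lambda^{\ell-2}$. Hence $\lambda^{\ell-2}\leq Ch^{n-2}$. The energy estimates give $h^{n-1}\leq C\lambda^{\ell-1}$, and the two inequalities force $\ell\geq n$.

\medskip
Section \ref{sec:pre} fixes notation. Section \ref{sec:height} proves the energy inequalities and states the three estimates on which the main results rest. The main results are deduced in Section \ref{sec:proofs}. The three estimates are proved in Section \ref{sec:high} for $n\geq3$ and in Section \ref{sec:three} for $n=2$. The appendices contain two standard lemmas and the examples.

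\section{Preliminaries}\label{sec:pre}
We regard $M$ as a domain in a closed manifold $\widetilde M$. In the analytic case we take $\widetilde M$ analytic near $M$. Let $N$ be the outward unit normal of $\partial M$. We write $B(y;t)$ for a ball of $\widetilde M$ and $\rho_y$ for the distance from $y$ in $\widetilde M$.

\begin{definition}
A \emph{free boundary minimal hypersurface} is a compact embedded minimal hypersurface $\Sigma\subset M$ with $\partial\Sigma\subset\partial M$ whose outward conormal $\eta$ equals $N$. Its \emph{touching set} is $T=\operatorname{int}\Sigma\cap\partial M$. It is \emph{properly embedded} if $T=\emptyset$.
\end{definition}

If $\Sigma$ has a unit normal $\n$, the second variation of area is
\[
Q(f,f)=\int_\Sigma |\nabla f|^2-(|A|^2+\ric(\n,\n))f^2-\int_{\partial\Sigma}A^{\partial M}(\n,\n)f^2 .
\]
Its null space consists of the \emph{Jacobi fields}. We call $\Sigma$ \emph{stable} if $Q\geq0$ on all of $C^\infty(\Sigma)$. As in \cite{GWZ,W}, the index in the definition of $\mc M(\Lambda,I)$ counts only normal variations supported away from the touching set.

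We say that $\Sigma_k$ \emph{converges to $\Sigma$ with multiplicity $m$} if it converges in Hausdorff distance and, locally over the complement of a finite set $\mc W\subset\Sigma$, consists of $m$ disjoint graphs tending smoothly to zero. For $n\leq6$, every sequence of connected elements of $\mc M(\Lambda,I)$ has a subsequence converging in this sense \cite[Theorem 1.1]{GWZ}.

Let $\Gamma$ be a free boundary minimal hypersurface with area at most $\Lambda$. The monotonicity formula \cite{GJ,GLZ} gives
\begin{equation}\label{eq:mono}
ct^n\leq\area(\Gamma\cap B(y;t))\leq Ct^n\qquad(y\in\Gamma,\ t\leq1).
\end{equation}
The divergence theorem, applied to $|f|$ times an extension of $N$, gives
\begin{equation}\label{eq:trace}
\int_{\partial\Gamma}|f|\leq C\int_\Gamma|\nabla f|+|f| .
\end{equation}
Combined with the Michael--Simon inequality \cite{MS}, this yields (cf.\ \cite{Ed})
\begin{equation}\label{eq:sob}
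\|f\|_{L^q(\Gamma)}\leq C\big(\|\nabla f\|_{L^2(\Gamma)}+\|f\|_{L^2(\Gamma)}\big).
\end{equation}
Here $q=2n/(n-2)$ if $n\geq3$, and $q$ is any fixed finite exponent if $n=2$. The constants do not depend on $\Gamma$.

The index bound enters our estimates only through the next lemma, which is proved in Appendix \ref{app:curv}.

\begin{lemma}\label{lem:curv}
Let $n\leq6$. Each $\Gamma\in\mc M(\Lambda,I)$ contains a set $P$ of at most $I$ points such that $|A|(y)\leq C/\min\{1,\dist(y,P)\}$, where $C=C(M,g,\Lambda)$.
\end{lemma}

From now on $\Sigma$ is connected and two-sided. The following foliation is the one familiar from rigidity theorems \cite{BBN,Am}; see Appendix \ref{app:fol}.

\begin{lemma}\label{lem:foliation}
If $\Sigma$ is stable, there is a foliation $\{\Sigma(s)\}_{|s|<\delta}$ in $\widetilde M$ with $\Sigma(0)=\Sigma$ such that each leaf has constant mean curvature $\HH(s)$ and meets $\partial M$ orthogonally along its boundary. Every sufficiently $C^3$-small graph over $\Sigma$ with these two properties is a leaf. We have $\HH'(0)\geq0$, with equality if and only if $\Sigma$ has a positive Jacobi field. If $(M,\partial M,g)$ is analytic, so is $\HH$.
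\end{lemma}

Let $\nu$ be the unit normal of the leaves, so that $\HH=\dv\nu$. Flowing along the normal trajectories identifies the union $\mc U$ of the leaves with $\Sigma\times(-\delta,\delta)$. In these coordinates
\[
g=\varphi^2ds^2+g_s,\qquad\varphi>0 .
\]
Write $\varphi_0=\varphi(\cdot,0)$, let $\pi:\mc U\to\Sigma$ be the projection, and let $\mc B(x;t)$ denote a ball of $\Sigma$. The derivative of $\area(\Sigma(s))$ is $\HH(s)\int_{\Sigma(s)}\varphi$. Hence $\HH$ vanishes at $0$ to order exactly $\ell-1$, where $\ell:=\ord(\Sigma)$.

The touching set is the union of the disjoint compact sets $T^\pm=\{x\in T:N=\pm\n\}$. We say that $\Sigma$ \emph{touches from at most one side} if one of them is empty. Choose small neighborhoods $O^\pm\subset\Sigma$ of $T^\pm$ whose closures are disjoint from each other and from $\partial\Sigma$. For small $\delta$, the set $M\cap\mc U$ is defined by
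\[
s\leq b^+(x)\ \text{ for }x\in O^+,\qquad s\geq-b^-(x)\ \text{ for }x\in O^- .
\]
Here $b^\pm\geq0$ is smooth on $\overline{O^\pm}$ and has zero set $T^\pm$. In particular
\begin{equation}\label{eq:quad}
0\leq b^\pm(x)\leq C\dist(x,T^\pm)^2 .
\end{equation}
Thus $\partial M\cap\mc U$ has three parts:
\begin{itemize}
\item the \emph{wall} $\partial\Sigma\times(-\delta,\delta)$, where $\langle N,\nu\rangle=0$;
\item the \emph{ceiling} $\{s=b^+\}$, where $s\geq0$ and $\langle N,\nu\rangle\geq1/2$;
\item the \emph{floor} $\{s=-b^-\}$, where $s\leq0$ and $\langle N,\nu\rangle\leq-1/2$.
\end{itemize}
Reversing $\n$ exchanges the ceiling and the floor.

Finally, let
\[
\mc Pf=-\dv_\Sigma(\varphi_0^2\nabla f)+\HH'(0)\varphi_0f ,
\]
with the Neumann condition on $\partial\Sigma$. This operator is nonnegative. Its kernel consists of the constants if $\HH'(0)=0$, and is trivial otherwise.

Constants $c,C>0$ may change from line to line and never depend on $k$. We often omit the index $k$.

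\section{Estimates for the height function}\label{sec:height}
In this section $\Sigma$ is stable, and $\Gamma\subset M\cap\mc U$ is a free boundary minimal hypersurface with area at most $\Lambda$. With $\nabla$ the gradient on $\Gamma$, set
\[
h=\max_\Gamma|s|,\qquad\tau=|\nu^\top|=\varphi|\nabla s|,\qquad E=\int_\Gamma\tau^2,\qquad\mc Lf=\dv_\Gamma(\varphi^2\nabla f).
\]
We assume throughout that $h$ is positive and small.

\subsection{Energy inequalities}
The tangential part of $\partial_s$ is $\varphi^2\nabla s$. Since $\Gamma$ is minimal, $\mc Ls=\dv_\Gamma\partial_s$. This is half the trace over $T\Gamma$ of the Lie derivative $2\varphi(\partial_s\varphi)ds^2+\partial_sg_s$ of $g$. That tensor has no mixed terms, so its traces over $T\Gamma$ and over the leaf differ by $O(\tau^2)$. Therefore
\begin{equation}\label{eq:height}
\mc Ls=\varphi\HH(s)+O(\tau^2).
\end{equation}
Suppose that $s$ attains its minimum at a point of $\Gamma$ that is interior or lies on the wall. There $\nabla s=0$ and the Hessian is nonnegative, so
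\begin{equation}\label{eq:mp}
\HH(\min s)\geq0 .
\end{equation}
Likewise $\HH(\max s)\leq0$ if the maximum is attained at such a point.

Let $\sigma$ be the signed measure on $\partial\Gamma$ with density $\varphi^2\partial_\eta s=\varphi\langle N,\nu\rangle$. Its positive part $\sigma^+$ is carried by the ceiling and its negative part $\sigma^-$ by the floor. On these two parts $|\sigma|$ is comparable to the boundary measure. Put $F=|\sigma|(\partial\Gamma)$. Integrating \eqref{eq:height} against $1$ and against $s$ gives
\begin{gather}
\sigma(\partial\Gamma)=\int_\Gamma\varphi\HH(s)+O(E),\label{eq:flux}\\
(1+O(h))E+\int_\Gamma\varphi s\HH(s)=\int_{\partial\Gamma}s\,d\sigma\leq hF .\label{eq:energy}
\end{gather}

\begin{lemma}\label{lem:upper}
If $\Sigma$ touches from at most one side, then $E\leq Ch\int_\Gamma|\HH(s)|$.
\end{lemma}
\begin{proof}
The measure $\sigma$ has a sign, so \eqref{eq:flux} gives $F\leq C\int_\Gamma|\HH(s)|+CE$. Insert this in \eqref{eq:energy} and absorb the term $ChE$.
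\end{proof}

\begin{definition}
We call $\Gamma$ \emph{thick} if $s(\Gamma)$ contains an interval of length $h/2$.
\end{definition}

\begin{lemma}\label{lem:lower}
If $\Gamma$ is thick, then $E\geq ch^n$ when $n\geq3$, and $E\geq ch^{21/10}$ when $n=2$.
\end{lemma}
\begin{proof}
Divide the interval into $j$ equal parts. One of them, say $(s_0-\epsilon h,s_0+\epsilon h)$ with $\epsilon=1/(4j)$, has a preimage of area at most $\Lambda/j$. Let $f=(\epsilon h-|s-s_0|)_+$. By H\"older's inequality,
\[
\|f\|_{L^2}\leq(\Lambda/j)^{1/2-1/q}\|f\|_{L^q}.
\]
For a large fixed $j$, \eqref{eq:sob} therefore gives $\|f\|_{L^q}^2\leq CE$. On the other hand, $f\geq ch$ on a ball of radius $ch$ centered at a point of $\Gamma$ where $s=s_0$. By \eqref{eq:mono}, $E\geq ch^{2+2n/q}$. Take $q=2n/(n-2)$ if $n\geq3$, and $q=40$ if $n=2$.
\end{proof}

\begin{lemma}\label{lem:thick}
Let $\Gamma_k\neq\Sigma$ be connected and converge to $\Sigma$ in Hausdorff distance. For large $k$, either $\Gamma_k$ is thick, or $\partial\Gamma_k$ lies on the wall and $\HH$ has a nonzero root. In particular, $\Gamma_k$ is thick if $\ell<\infty$, and $\Gamma_k$ is thick or a leaf if $\HH\equiv0$.
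\end{lemma}
\begin{proof}
Suppose that $\Gamma_k$ is not thick along a subsequence. After reversing $\n$ we may assume $s>h/2$ on $\Gamma_k$. Then $\Gamma_k$ does not meet the floor.

We claim that $T^+=\emptyset$. Otherwise fix $p\in T^+$ and put $r=\min_{\Gamma_k}\rho_p$, so that $r\to0$. By \eqref{eq:quad} at a nearest point, $h\leq Cr^2$. Let $y$ minimize
\[
\Psi=\rho_p^2+r^{3/2}s-Ks^2,\qquad K=(n+1)\max\varphi^2,
\]
on $\Gamma_k$. Since $\Psi-\rho_p^2=O(r^{7/2})$, we have $r\leq\rho_p(y)\leq2r$.

Suppose $y\in\partial\Gamma_k$, so that $y$ is on the ceiling. There $\partial_N\rho_p^2=O(r^2)$, because $p\in\partial M$, and $\partial_Ns\geq c$. Hence $\partial_\eta\Psi\geq cr^{3/2}-Cr^2>0$, which is impossible at a minimum.

So $y$ is interior, and the ambient gradient of $\Psi$ is normal to $\Gamma_k$ at $y$. This gradient has length at least $r$. Its $\nu$-component is $O(r^{3/2})$, since $\partial_\nu\rho_p^2=O(|s|+\rho_p^2)$. Thus $\tau(y)\to1$. As $\Gamma_k$ is minimal,
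\[
\Delta\Psi(y)=2n-2K\varphi^{-2}\tau^2+o(1)<0,
\]
again a contradiction. This proves the claim.

Hence $\partial\Gamma_k$ lies on the wall. By \eqref{eq:mp} and its counterpart, $\HH$ has a root in $s(\Gamma_k)\subset(h/2,h]$. If $\HH\equiv0$, then $|\mc Ls|\leq C|\nabla s|^2$ and $\partial_\eta s=0$. The strong maximum principle and Hopf's lemma then show that $s$ is constant.
\end{proof}

\subsection{The three main estimates}
The first estimate concerns surfaces. It holds for every touching set and every value of $\ell$.

\begin{theorem}\label{thm:three}
Let $n=2$. There is no sequence of thick $\Gamma_k$ with area at most $\Lambda$ and $0<h_k\to0$.
\end{theorem}

In the other two estimates $3\leq n\leq6$, and $\Sigma_k\in\mc M(\Lambda,I)$ converges to $\Sigma$ with multiplicity $m\geq2$. Over compact subsets of $\Sigma\setminus\mc W$, we write its sheets as graphs $s=u^i_k(x)$ with $u^1_k<\dots<u_k^m$.

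\begin{theorem}\label{thm:sheets}
After passing to a subsequence and enlarging the finite set $\mc W$, there are $\lambda_k\to0^+$ and constants $a_1\leq\dots\leq a_m$, not all zero, such that $u^i_k/\lambda_k\to a_i$ locally smoothly on $\Sigma\setminus\mc W$. Moreover:
\begin{enumerate}
\item $\HH'(0)=0$;
\item $a_m\leq0$ if $T^+\neq\emptyset$, and $a_1\geq0$ if $T^-\neq\emptyset$.
\end{enumerate}
In particular $\ell\geq3$, and $\Sigma$ touches from at most one side.
\end{theorem}

\begin{theorem}\label{thm:high}
If $\ell<\infty$, then $\ell\geq n$. If in addition $T=\emptyset$, then $\ell$ is even and $\area(\Sigma(s))$ has a strict local maximum at $s=0$.
\end{theorem}

\section{The order of the limit}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:noindex}]
Suppose that $\ell<\infty$. By Lemma \ref{lem:thick}, $\Sigma_k$ is thick for large $k$. When $n=2$ this contradicts Theorem \ref{thm:three}. In case (2), Lemmas \ref{lem:upper} and \ref{lem:lower} give $ch_k^n\leq E_k\leq Ch_k^\ell$. Since $h_k\to0$, we get $\ell\leq n$.
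\end{proof}

\begin{lemma}\label{lem:stable}
Let $\Sigma_k$ have bounded area and converge to $\Sigma$ with multiplicity $m\geq2$. Then $\Sigma$ is stable, and any choice of components of the $\Sigma_k$ converges to $\Sigma$ in Hausdorff distance.
\end{lemma}
\begin{proof}
The first assertion is the usual argument \cite{Sh,ACS}. Normalize the difference of the top and bottom sheets at one point. By the Harnack inequality it subconverges to a positive solution of the Jacobi equation, with its boundary condition, on $\Sigma\setminus\mc W$. Hence $Q(f,f)\geq0$ for all $f$ vanishing near $\mc W$. Such functions are dense in $H^1(\Sigma)$ because $n\geq2$.

For the second assertion, fix a small $r>0$. For large $k$, $\Sigma_k$ consists of $m$ connected graphs over the complement of the $r$-neighborhood of $\mc W$. A component containing none of them has area at most $Cr^n$ by \eqref{eq:mono}. For small $r$ this contradicts the lower bound in \eqref{eq:mono} with $t=1$.
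\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:stable}, $\Sigma$ is stable and is the Hausdorff limit of components of $\Sigma_k$ different from $\Sigma$. If $n=2$, Theorem \ref{thm:noindex}(1) gives $\ell=\infty$.

Let $n\geq3$. By Theorem \ref{thm:sheets}, $\Sigma$ touches from at most one side. If $\ell<\infty$, then $\ell\leq n$ by Theorem \ref{thm:noindex}(2), and $\ell\geq n$ by Theorem \ref{thm:high}. The latter theorem also gives assertion (1).

If $\Sigma$ is one-sided, lift everything to the double cover of a tubular neighborhood in which $\Sigma$ becomes two-sided. All our arguments take place in such a neighborhood. The inequalities \eqref{eq:mono}--\eqref{eq:sob} hold for the lifts, and so does the conclusion of Lemma \ref{lem:curv}, with $2I$ points. Hence the same proof applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:analytic}]
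(2) Suppose $m\geq2$. Then $\ell=\infty$, so $\HH\equiv0$ by analyticity. By Lemma \ref{lem:thick} and Theorem \ref{thm:three}, $\Sigma_k$ is a single leaf for large $k$. This contradicts $m\geq2$.

(1) By \eqref{eq:mono} the number of components is bounded, so it suffices to consider connected hypersurfaces. By the maximum principle all touching sets are empty. Take any sequence in $\mc M(\Lambda,I)$ and pass to a subsequence converging to $\Sigma$ with multiplicity $m$. Lift to the double cover if $\Sigma$ is one-sided.

If $m=1$, the convergence is smooth everywhere by the theorems of Allard and Gr\"uter--Jost \cite{GJ} (see \cite{ACS}). If $m\geq2$, then $\ell=\infty$ by Theorem \ref{thm:main}, because $n\in\{2,3,5\}$. Thus $\HH\equiv0$. The maximum principle, applied to \eqref{eq:height} as in Lemma \ref{lem:thick}, shows that every component is a leaf. In both cases the curvature is bounded along the subsequence. This proves the uniform bound.

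In both cases each component is also a small graph over $\Sigma$. In the coordinates of Appendix \ref{app:fol}, the Lyapunov--Schmidt reduction makes such graphs critical points of area restricted to a finite-dimensional analytic family, as in \cite{Si}. By the \L ojasiewicz gradient inequality, an analytic function is constant on its critical set near a given critical point. So the areas are eventually constant along the subsequence. Hence no sequence has pairwise distinct areas.
\end{proof}

\section{The case of dimension at least four}\label{sec:high}
Here $3\leq n\leq 6$, and $h,\tau,E,\mc L$ refer to $\Sigma_k$. Let $P_k\subset\Sigma$ be the projection of the set given by Lemma \ref{lem:curv}. Pass to a subsequence and enlarge $P_k$ and $\mc W$, so that $\#P_k$ is bounded, $\emptyset\neq\mc W\subset P_k$, and $P_k\to\mc W$. With $d=\dist_\Sigma(\cdot,P_k)$, we have $|A|\leq C/(d\circ\pi)$ on $\Sigma_k$.

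\subsection{Minimal graphs}
The next lemma follows an argument of \cite{GWZ,W}.

\begin{lemma}\label{lem:graph}
There are $\epsilon_0,t_0>0$ with the following property. Suppose that $0<t\leq\min\{t_0,d(x)/2\}$ and that $|s|\leq\epsilon_0t$ on the part of $\Sigma_k$ over $\mc B(x;t)$. Then $\tau\leq1/4$ at every point of $\Sigma_k$ over $x$.
\end{lemma}
\begin{proof}
For small $t_0$ the ball misses one of $O^\pm$, say $O^-$. Over the ball, $|\nabla\tau|\leq|A|+C\leq C/t$. Suppose that $\tau(y)>1/4$ at a point $y$ over $x$, and follow $-\nabla s/|\nabla s|$ from $y$. This field is tangent to $\partial\Sigma_k$ on the wall and points inward on the ceiling. So the curve continues for a length $ct$, stays over the ball, and has $\tau\geq1/8$. Along it $s$ decreases by at least $c't$. This is impossible if $2\epsilon_0<c'$.
\end{proof}

Boundary points of $\Sigma_k$ on the floor or ceiling have $\tau\geq1/2$. Interior points of $\Sigma_k$ on the wall have $\tau=1$. Hence $\pi|_{\Sigma_k}$ is a covering map over any connected set on which the conclusion of the lemma holds. Since $\Sigma_k$ is embedded, its sheets are ordered by $s$ and are therefore graphs. If the set meets the region where the $u^i$ are already defined, there are $m$ sheets, and they extend the $u^i$.

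The area of a graph $s=u(x)$ is $\int\mc F(x,u,\nabla u)$, where
\[
\mc F(x,s,\xi)=J(x,s)\sqrt{1+\varphi^2|\xi|_{g_s}^2},\qquad J(x,0)=1,\qquad\partial_sJ=\varphi\HH J .
\]
Each sheet satisfies
\begin{equation}\label{eq:EL}
\int\mc F_\xi\cdot\nabla\psi+\mc F_s\psi=0
\end{equation}
for all compactly supported $\psi$, which need not vanish on $\partial\Sigma$. For bounded $\xi$, the matrix $\mc F_{\xi\xi}$ is bounded and positive definite, and
\begin{equation}\label{eq:F}
\mc F_s=\varphi\HH J+O(|\xi|^2),\qquad\mc F_{\xi s}=O(|\xi|),\qquad\mc F_{ss}=\partial_s(\varphi\HH J)+O(|\xi|^2).
\end{equation}
Since $\mc F_\xi(x,s,0)=0$ and $\HH(0)=0$, we may read \eqref{eq:EL} as a homogeneous linear equation for $u^i_k$ with a conormal boundary condition. Its coefficients converge to those of $\mc P$, locally smoothly on $\Sigma\setminus\mc W$.

\subsection{Proof of Theorem \ref{thm:sheets}}
Fix $r_0$ so small that the closed balls of radius $2r_0$ about the points $p\in\mc W$ are disjoint. We also require that such a ball meet $\partial\Sigma$, $T^+$ or $T^-$ only if its center lies in that set, and that it lie in $O^\pm$ if $p\in T^\pm$. Put
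\[
\lambda=\lambda_k=\max_i\max\{|u^i_k(x)|:\dist(x,\mc W)\geq r_0\}>0 .
\]

We need three barriers. Let $\tilde s=s-C_*s^2$ with $C_*$ large and fixed. By \eqref{eq:height}, for large $k$,
\begin{equation}\label{eq:bar1}
\mc L\tilde s\leq C_0|s| .
\end{equation}
On a minimal hypersurface $\Delta\rho_q^2=2n+O(\rho_q^2)$. Hence $\Delta\rho_q^{-1/2}\leq(\frac54-\frac n2+O(\rho_q^2))\rho_q^{-5/2}$. As $n\geq3$, it follows that for small $\rho_q>0$,
\begin{equation}\label{eq:bar2}
\mc L\rho_q^2\geq c,\qquad\mc L\rho_q^{-1/2}\leq0 .
\end{equation}

\begin{claim}\label{cl:low}
If $p\in\mc W\setminus T^-$, then $s\geq-3\lambda$ on $\Sigma_k$ over $\mc B(p;r_0)$. If $p\in\mc W\setminus T^+$, then $s\leq3\lambda$ there.
\end{claim}
\begin{proof}
By symmetry we prove only the first statement. For large $k$, $\Sigma_k$ does not meet the floor over the closed ball. Let $-h'$ be the minimum of $s$ over that ball, and assume $h'>0$. Set
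\[
\zeta=C_1\rho_p^2\quad\text{if }p\notin\partial\Sigma,\qquad\zeta=C_1\big(\rho_p^2+C_2r_0\dist(\cdot,\partial M)\big)\quad\text{if }p\in\partial\Sigma .
\]
Choose $C_1,C_2$ large and then $r_0$ small. For large $k$ we then have $\mc L\zeta>C_0$ and $0\leq\zeta\leq1/4$ over the ball, and $\partial_\eta\zeta<0$ on the wall.

Let $y$ minimize $\Psi=\tilde s-h'\zeta$ over the closed ball. Then $\Psi(y)\leq-h'$, so $-h'\leq s(y)\leq-h'/3$. In particular $y$ is not on the ceiling. At $y$ we have $\mc L\Psi<0$, and on the wall we have $\partial_\eta\Psi>0$. Therefore $\dist(\pi(y),p)=r_0$, and $h'\leq3\lambda$.
\end{proof}

Claim \ref{cl:low} bounds $u^i_k/\lambda_k$ from both sides near each point of $\mc W\setminus T$. Near a point of $\mc W\cap T^\pm$ it gives a bound from one side. The Harnack inequality for $4\lambda_k\pm u^i_k$ then gives the other bound on compact subsets of the punctured ball. So, along a subsequence, $u^i_k/\lambda_k\to v^i$ locally smoothly on $\Sigma\setminus\mc W$. The limits satisfy $\mc Pv^i=0$ and $v^1\leq\dots\leq v^m$. By the choice of $\lambda_k$, they are not all zero.

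The next claim plays the role of the one-sided Harnack inequality of \cite{W}, from which we take the choice of the radii $R_j$.

\begin{claim}\label{cl:sign}
If $p\in\mc W\cap T^+$, then $\min_{\partial\mc B(p;r)}v^m\leq Cr^2$ for all small $r$, with $C$ independent of $r$.
\end{claim}
\begin{proof}
Let $\beta=\min\{1,\min_{\partial\mc B(p;r)}v^m\}$. It suffices to show $\beta\leq Cr^2$. Write $|x|=\dist_\Sigma(x,p)$. By Claim \ref{cl:low} and \eqref{eq:quad}, on $\Sigma_k$ over a point $x\in\mc B(p;r_0)$ we have
\begin{equation}\label{eq:pinch}
-3\lambda\leq s\leq C|x|^2 .
\end{equation}
Let $q_j$ be the points of $P_k$ in $\mc B(p;r_0)$. They tend to $p$, and $p$ is one of them. Put $R_j=K(\lambda+|q_j|^2)$.

Suppose that $|x|\leq r$ and that $x$ lies in no $\mc B(q_j;R_j)$. Then $d(x)=\dist(x,q_j)\leq r$ for some $j$. By \eqref{eq:pinch}, over $\mc B(x;d(x)/2)$,
\[
|s|\leq C\big(\lambda+|q_j|^2+d(x)^2\big)\leq C(K^{-1}+r)\,d(x).
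\]
So Lemma \ref{lem:graph} applies at $x$ once $K$ is large and fixed and $r$ is small. Let $\Omega$ be the component of $\overline{\mc B(p;r)}\setminus\bigcup_j\mc B(q_j;R_j)$ that contains $\partial\mc B(p;r)$. The top sheet extends to a graph $\Gamma$ over $\Omega$. On $\Gamma$ consider
\[
\Psi=\frac{\tilde s}{\lambda}-C_3\rho_p^2+C_4\sum_j\Big(\frac{R_j}{\rho_{q_j}}\Big)^{1/2}.
\]
For large $C_3$, \eqref{eq:bar1}, \eqref{eq:bar2} and \eqref{eq:pinch} give $\mc L\Psi<0$ wherever $s\leq\lambda$. Over $\partial\mc B(q_j;R_j)$ we have $\rho_{q_j}\leq CR_j$ by \eqref{eq:pinch}. So $\Psi\geq1-Cr^2$ there if $C_4$ is large. Over $\partial\mc B(p;r)$, and wherever $s\geq\lambda$, we have $\Psi\geq\beta-Cr^2-o(1)$. The minimum principle now gives
\begin{equation}\label{eq:Psi}
\Psi\geq\beta-Cr^2-o(1)\quad\text{on }\Gamma .
\end{equation}

The number of the $q_j$ is bounded. By comparing volumes, we find $x_k$ with $|x_k|\leq\lambda^{2/3}$ and $\dist(x_k,q_j)\geq c\lambda^{2/3}$ for all $j$. The triangle inequality gives $\dist(x_k,q_j)\geq c(\lambda^{2/3}+|q_j|)$, and so
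\[
R_j/\dist(x_k,q_j)\leq C(\lambda^{1/3}+|q_j|)\to0 .
\]
Thus the balls $\mc B(q_j;R_j)$ subtend angles tending to zero at $x_k$. Some geodesic from $x_k$ reaches $\partial\mc B(p;r)$ without meeting them, so $x_k\in\Omega$. Over $x_k$ we have $s\leq C\lambda^{4/3}$ by \eqref{eq:pinch}, and the sum in $\Psi$ tends to zero. Hence $\Psi\leq o(1)$ there, and \eqref{eq:Psi} gives $\beta\leq Cr^2$.
\end{proof}

Let $p\in\mc W\cap T^+$. Near $p$ we have $-3\leq v^1\leq v^m$. The Harnack inequality for $v^m+4$ on the spheres $\partial\mc B(p;r)$, together with Claim \ref{cl:sign}, bounds $v^m$ from above near $p$. Points of $\mc W\cap T^-$ are treated symmetrically. So all the $v^i$ are bounded.

Points have zero capacity, so the $v^i$ extend to solutions of $\mc Pv^i=0$ on $\Sigma$. They are not all zero. Hence $\HH'(0)=0$, and each $v^i$ is a constant $a_i$.

Finally let $p\in T^+$. If $p\in\mc W$, letting $r\to0$ in Claim \ref{cl:sign} gives $a_m\leq0$. If $p\notin\mc W$, the same follows from $u^m_k(p)\leq b^+(p)=0$. The statement for $T^-$ is symmetric. \qed

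\subsection{Proof of Theorem \ref{thm:high}}
By Theorem \ref{thm:sheets} we have $\ell\geq3$, and we may assume $T^-=\emptyset$. Write
\[
\HH(s)=\alpha s^{\ell-1}+O(|s|^\ell),\quad\alpha\neq0,\qquad\mu^{\ell-1}=\int_{\Sigma_k}|s|^{\ell-1}.
\]
By Lemmas \ref{lem:stable} and \ref{lem:thick}, a component of $\Sigma_k$ on which $|s|$ reaches $h$ is thick. Lemmas \ref{lem:upper} and \ref{lem:lower} therefore give
\begin{equation}\label{eq:two}
ch^n\leq E\leq Ch\mu^{\ell-1}.
\end{equation}

\begin{claim}\label{cl:neg}
We have $\alpha\int_0^1((1-t)a_1+ta_m)^{\ell-2}\,dt<0$. If $T=\emptyset$, then $\ell$ is even and $\alpha<0$.
\end{claim}
\begin{proof}
Suppose first that $T=\emptyset$, so that $\sigma=0$. By \eqref{eq:flux} and \eqref{eq:two}, $\int\varphi\HH(s)=O(h\mu^{\ell-1})$. If $\ell$ were odd, this integral would have absolute value at least $c\mu^{\ell-1}$. So $\ell$ is even. By \eqref{eq:energy}, $\int\varphi s\HH(s)<0$, so $\alpha<0$. The inequality follows because $(a_1,a_m)\neq(0,0)$.

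If $T^+\neq\emptyset$, then $a_m\leq0$ and $a_1<0$. The minimum of $s$ is negative, so it is not attained on the ceiling. By \eqref{eq:mp}, $\alpha t^{\ell-1}>0$ for $t<0$. Thus $\alpha t^{\ell-2}<0$ for $t<0$, and the inequality again follows.
\end{proof}

This proves the second assertion of the theorem. For the first, we cut out the necks. By Lemma \ref{lem:graph}, $\tau\leq1/4$ over $\{d\geq2h/\epsilon_0\}$. Pass to a subsequence along which the distances between points of $P_k$, and their distances to $\partial\Sigma$, divided by $h$, converge in $[0,\infty]$. We can then cover $\{d<2h/\epsilon_0\}$ by a bounded number of balls $\mc B(z_j;Kh)$, with $K$ fixed and $z_j\to\mc W$, such that:
\begin{itemize}
\item $\dist(z_i,z_j)/h\to\infty$ for $i\neq j$;
\item either $z_j\in\partial\Sigma$ or $\dist(z_j,\partial\Sigma)/h\to\infty$.
\end{itemize}
The complement $\Omega$ of these balls is connected. So the $u^i$ extend to $\Omega$, with $|\nabla u^i|\leq C$ and $\int_\Omega|\nabla u^i|^2\leq CE$.

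Choose cutoff functions $\chi_1,\chi$ with values in $[0,1]$ and gradients at most $C/h$. Let $\chi_1$ vanish on the balls $\mc B(z_j;2Kh)$ and equal $1$ outside the balls $\mc B(z_j;3Kh)$. Let $\chi$ vanish on the latter balls and equal $1$ outside the balls $\mc B(z_j;4Kh)$.

\begin{claim}\label{cl:Lp}
We have $\mu\leq C\lambda$, and $\chi_1u^i/\lambda\to a_i$ in $L^{\ell-1}(\Sigma)$.
\end{claim}
\begin{proof}
By \eqref{eq:two}, $\int_\Sigma|\nabla(\chi_1u^i)|^2\leq CE+Ch^n\leq CE$. Let $c_i$ be the mean of $\chi_1u^i$. Since $|u^i|\leq h$ and $\ell\geq3$, the Poincar\'e inequality on $\Sigma$ gives
\begin{equation}\label{eq:poinc}
\int_\Sigma|\chi_1u^i-c_i|^{\ell-1}\leq Ch^{\ell-3}E\leq Ch^{\ell-2}\mu^{\ell-1}=o(\mu^{\ell-1}).
\end{equation}
By \eqref{eq:mono} and \eqref{eq:two}, the part of $\Sigma_k$ over the balls $\mc B(z_j;3Kh)$ contributes at most $Ch^{n+\ell-1}=o(\mu^{\ell-1})$ to $\mu^{\ell-1}$. Hence $\mu\leq C\max_i|c_i|$. Restricting \eqref{eq:poinc} to a fixed ball away from $\mc W$ gives $c_i=a_i\lambda+o(\lambda+\mu)$. It follows that $\mu\leq C\lambda$, and then \eqref{eq:poinc} gives the convergence.
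\end{proof}

Let $w=u^m-u^1>0$ and $u_t=u^1+tw$. Subtracting the equations \eqref{eq:EL} for $u^m$ and $u^1$ gives
\[
\int_\Omega(\mathbf a\nabla w+\mathbf bw)\cdot\nabla\psi+(\mathbf b\cdot\nabla w+\mathbf cw)\psi=0 .
\]
Here $\mathbf a,\mathbf b,\mathbf c$ are the averages over $t\in[0,1]$ of $\mc F_{\xi\xi},\mc F_{\xi s},\mc F_{ss}$ at $(x,u_t,\nabla u_t)$. Take $\psi=\chi^2/w$. The two terms $\chi^2\mathbf b\cdot\nabla\log w$ cancel. Completing the square in $\nabla\log w$ leaves
\[
0\leq\int_\Omega\mathbf a\nabla\chi\cdot\nabla\chi+2\chi\,\mathbf b\cdot\nabla\chi+\mathbf c\chi^2 .
\]
We have $\int|\nabla\chi|^2\leq Ch^{n-2}$ and $\partial_s(\varphi\HH J)=\alpha(\ell-1)\varphi_0s^{\ell-2}+O(|s|^{\ell-1})$. So \eqref{eq:F} and Claim \ref{cl:Lp} yield
\[
-\alpha(\ell-1)\int_\Omega\varphi_0\chi^2\int_0^1u_t^{\ell-2}\,dt\leq C\big(h^{n-2}+E+\lambda^{\ell-1}\big).
\]
By Claims \ref{cl:neg} and \ref{cl:Lp}, the left side divided by $\lambda^{\ell-2}$ has a positive limit. Also $E\leq Ch\lambda^{\ell-1}$. Therefore $\lambda^{\ell-2}\leq Ch^{n-2}$.

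On the other hand, \eqref{eq:two} and Claim \ref{cl:Lp} give $h^{n-1}\leq C\lambda^{\ell-1}$. Thus
\[
\lambda^{(\ell-2)(n-1)}\leq C\lambda^{(\ell-1)(n-2)} .
\]
Since $\lambda\to0$, we get $(\ell-2)(n-1)\geq(\ell-1)(n-2)$, that is, $\ell\geq n$. \qed

\section{The three-dimensional case}\label{sec:three}
We prove Theorem \ref{thm:three} by contradiction. Let $\Gamma_k$ be thick, with area at most $\Lambda$ and $h=h_k\to0$.

\subsection{The limiting flux}
Since $\HH'(0)\geq0$, we have $s\HH(s)\geq-Ch^3$ on $\Gamma_k$. So \eqref{eq:energy} gives $E\leq C(hF+h^3)$. Together with Lemma \ref{lem:lower}, this implies
\begin{equation}\label{eq:EF}
E\leq ChF,\qquad F\geq ch^{11/10}.
\end{equation}
Let $\hat\sigma_k^\pm=\pi_\#\sigma_k^\pm/F$ and $\hat\sigma_k=\hat\sigma_k^+-\hat\sigma_k^-$. Along a subsequence, $\hat\sigma_k^\pm$ converges weakly to a measure $\sigma_\infty^\pm$. Since $b^\pm\leq h$ on the support of $\hat\sigma_k^\pm$, the limit is supported in $T^\pm$. The two masses add up to $1$, so $\sigma_\infty=\sigma_\infty^+-\sigma_\infty^-$ is nonzero.

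If $\HH'(0)=0$, then \eqref{eq:flux} and \eqref{eq:EF} give $\sigma_k(\partial\Gamma_k)=O(h^2+E)=o(F)$. So in every case $\sigma_\infty$ annihilates the kernel of $\mc P$.

Let $e_j$ be an orthonormal basis of eigenfunctions of $\mc P$, with eigenvalues $\gamma_j$. Let
\[
G=\sum_{\gamma_j>0}\gamma_j^{-1}e_j\otimes e_j
\]
be the Green function. Put $\kappa=1/\area(\Sigma)$ if $\HH'(0)=0$, and $\kappa=0$ otherwise. Then $\kappa\,\sigma_\infty(\Sigma)=0$.

\subsection{Green's identity at a touching point}
Set $r=h^{3/4}$. For $z\in T$, choose $\beta_z\geq0$ supported in $\mc B(z;r)$ and depending continuously on $z$, with $\int\beta_z=1$ and $|\nabla^j\beta_z|\leq Cr^{-2-j}$ for $j=0,1$. Let $f_z=\int G(\cdot,x)\beta_z(x)\,dx$. Then $\mc Pf_z=\beta_z-\kappa$, with the Neumann condition. Write $R=r+\dist(\cdot,z)$. The standard estimates for a Green function on a surface, together with Schauder estimates at scale $r$, give
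\begin{equation}\label{eq:green}
|f_z|\leq C|\log r|,\qquad|\nabla f_z|\leq CR^{-1},\qquad|\nabla^2f_z|\leq CR^{-2}.
\end{equation}

\begin{lemma}\label{lem:green}
Uniformly in $z\in T$,
\[
\int_{\partial\Gamma_k}f_z\circ\pi\,d\sigma_k=\int_{\Gamma_k}s\,(\beta_z\circ\pi-\kappa)+o(F).
\]
\end{lemma}
\begin{proof}
Let $f=f_z$ and $\bar f=f\circ\pi$. Green's identity reads
\[
\int_{\partial\Gamma_k}\bar f\,d\sigma_k=\int_{\Gamma_k}(\bar f\mc Ls-s\mc L\bar f)+\int_{\partial\Gamma_k}\varphi^2s\,\partial_\eta\bar f .
\]
By \eqref{eq:height}, $\mc Ls=\HH'(0)\varphi_0s+O(h^2+\tau^2)$.

Since $\Gamma_k$ is minimal, $\Delta\bar f$ is the trace over $T\Gamma_k$ of the ambient Hessian of $\bar f$. Along the leaves this Hessian equals $\nabla^2f+O(h|\nabla f|)$. Its components involving $\nu$ are $O(|\nabla f|)$. Therefore
\[
\mc L\bar f=\dv_\Sigma(\varphi_0^2\nabla f)\circ\pi+O\big((h+\tau^2)|\nabla^2f|+(h+\tau)|\nabla f|\big).
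\]
Using \eqref{eq:green} and $h\tau/R\leq\tau^2+h^2/R^2$, we obtain
\[
\big|\bar f\mc Ls-s\mc L\bar f-s\,(\mc Pf)\circ\pi\big|\leq C(h^2+\tau^2)|\log r|+Ch^2R^{-2}+Ch\tau^2r^{-2}.
\]
Since $h\leq r$, \eqref{eq:mono} gives $\int_{\Gamma_k}R^{-2}\leq C|\log r|$. So the integral of the right side is at most
\[
C(h^2+E)|\log r|+Ch^{-1/2}E,
\]
which is $o(F)$ by \eqref{eq:EF}.

It remains to bound the boundary integral. The floor and ceiling contribute at most $ChF/r=Ch^{1/4}F$. On the wall $\partial_\eta\bar f=O(h)$, by the Neumann condition and because $T$ is at positive distance from $\partial\Sigma$. The length of $\partial\Gamma_k$ is bounded by \eqref{eq:trace}. So the wall contributes $O(h^2)=o(F)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:three}}
Let $z\in T^\pm$. By \eqref{eq:quad}, $\pm s\leq Cr^2$ on $\Gamma_k$ over $\mc B(z;r)$. By \eqref{eq:mono}, $\int_{\Gamma_k}\beta_z\circ\pi\leq C$. Hence
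\[
\pm\int_{\Gamma_k}s\,\beta_z\circ\pi\leq Ch^{3/2}=o(F).
\]
Let $\omega_k^\pm$ be the measure on $\Sigma$ with density $\int\beta_z\,d\sigma^\pm_\infty(z)$, and let $\omega_k=\omega_k^+-\omega_k^-$. Then $\omega_k^\pm$ is supported in $O^\pm$ and converges weakly to $\sigma_\infty^\pm$. Integrate Lemma \ref{lem:green} against $\sigma_\infty$ and divide by $F$. The term with $\kappa$ drops out, and we get
\begin{equation}\label{eq:nonpos}
\limsup_{k\to\infty}\iint G\,d\omega_k\,d\hat\sigma_k\leq0 .
\end{equation}

We now show that this limit is positive. Let $\mc K_t\geq0$ be the heat kernel of $\mc P$. For $0<t\leq1$,
\[
G=G_t+\int_0^t(\mc K_{t'}-\kappa)\,dt',\qquad G_t=\sum_{\gamma_j>0}\gamma_j^{-1}e^{-\gamma_jt}\,e_j\otimes e_j ,
\]
and $G_t$ is continuous. The sets $\overline{O^+}$ and $\overline{O^-}$ are disjoint. So $\mc K_{t'}$ is bounded on their product, uniformly for $t'\leq1$. The terms pairing measures of the same sign involve $\mc K_{t'}$ with a positive sign. Hence $\iint(G-G_t)\,d\omega_k\,d\hat\sigma_k\geq-Ct$, and
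\[
\liminf_{k\to\infty}\iint G\,d\omega_k\,d\hat\sigma_k\geq\sum_{\gamma_j>0}\gamma_j^{-1}e^{-\gamma_jt}\Big(\int e_j\,d\sigma_\infty\Big)^2-Ct .
\]
The sum is positive, because $\sigma_\infty$ is nonzero and annihilates the kernel of $\mc P$. It increases as $t$ decreases. For small $t$ the right side is therefore positive, contradicting \eqref{eq:nonpos}. \qed

\appendix
\section{Proof of Lemma \ref{lem:foliation}}\label{app:fol}
Let $b$ be the signed distance to $\partial M$. Let $\zeta$ be a cutoff function on $\Sigma$, equal to $1$ near $\partial\Sigma$ and supported in a thin collar of $\partial\Sigma$. Define $\Phi(x,t)$ by flowing $\exp_x(t\n)$ along $\nabla b$ for the time $\zeta(x)\big(b(x)-b(\exp_xt\n)\big)$. Then $\Phi$ gives coordinates near $\Sigma$ and maps $\partial\Sigma\times\{t\}$ into $\partial M$. In the analytic case it is analytic in $t$. After dividing $t$ by a positive function of $x$, we have $\langle\partial_t\Phi,\n\rangle=1$ at $t=0$.

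For small $u\in C^{2,1/2}(\Sigma)$, let $H(u)$ be the mean curvature of the graph of $u$, and let $\n_u$ be its unit normal. Consider the map
\[
(u,c)\longmapsto\Big(H(u)-c,\ -\langle\n_u,N\rangle|_{\partial\Sigma},\ \int_\Sigma u\Big).
\]
With $L=\Delta+|A|^2+\ric(\n,\n)$, its linearization at $(0,0)$ is
\[
(u,c)\longmapsto\Big(-Lu-c,\ \partial_\eta u-A^{\partial M}(\n,\n)u,\ \int_\Sigma u\Big),
\]
which is Fredholm of index zero. An element of its kernel satisfies $Q(u,u)=c\int u=0$. By stability, $u$ is zero or a first eigenfunction. Since $\int u=0$, we get $u=0$ and then $c=0$.

The inverse function theorem gives a locally unique curve $(u_s,\HH(s))$ that is mapped to $(0,0,s)$. It is analytic in the analytic case. The function $\varphi_0=\partial_su_s|_{s=0}$ satisfies
\[
Q(\varphi_0,f)=\HH'(0)\int f\quad\text{for all }f,\qquad\int\varphi_0=1 .
\]
Thus $\HH'(0)=Q(\varphi_0,\varphi_0)\geq0$. If $\HH'(0)=0$, then $\varphi_0$ is a first eigenfunction, hence a positive Jacobi field. If $\HH'(0)>0$, testing with the negative part of $\varphi_0$ gives $\varphi_0\geq0$. The strong maximum principle and Hopf's lemma then give $\varphi_0>0$. In both cases the graphs of $u_s$ form a foliation. Finally, testing with a positive Jacobi field, if there is one, gives $\HH'(0)=0$. \qed

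\section{Proof of Lemma \ref{lem:curv}}\label{app:curv}
We use the curvature estimate of \cite[Theorem 3.2]{GWZ} in its scale-invariant form, as in \cite[\S4.1]{W}. It states that there are $r_1,C>0$, depending only on $(M,g)$ and $\Lambda$, with the following property. If $\Gamma$ is stable away from its touching set in $B(y;r)$, where $y\in\Gamma$ and $r\leq r_1$, then $|A|(y)\leq C/r$. The constant is independent of $r$ because the blow-up proof uses the area bound only through \eqref{eq:mono}.

Let $r(y)$ be the supremum of such radii $r\leq r_1$. This is a positive Lipschitz function on $\Gamma$. Choose $y_1,y_2,\dots$ successively, with $y_j$ minimizing $r$ on the compact set
\[
\{y\in\Gamma:\ r(y)\leq r_1/2,\ \dist(y,y_i)\geq4r(y)\text{ for all }i<j\},
\]
as long as this set is nonempty. The numbers $r(y_j)$ are nondecreasing. So the balls $B(y_j;2r(y_j))$ are disjoint, and each contributes at least one to the index. The process therefore stops after at most $I$ steps. With $P=\{y_j\}$, every $y$ then satisfies $r(y)\geq\min\{r_1/2,\dist(y,P)/4\}$. \qed

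\section{Proof of Theorem \ref{thm:examples}}\label{app:ex}
We cut off a small catenoid and change the metric to make it minimal. Related local models appear in \cite{DHLS}.

Give $X$ a metric whose interior contains the Euclidean ball $\{|x|<5\}$. Let $g$ be the product metric on $X\times S^1$, and let $t$ be the coordinate on $S^1$ near $0$. The catenoid with waist radius $\varepsilon$ is $\{|t|=U_\varepsilon(|x|)\}$, where
\[
U_\varepsilon(r)=\int_\varepsilon^r\frac{\varepsilon^{n-1}\,dy}{\sqrt{y^{2n-2}-\varepsilon^{2n-2}}}.
\]
Let $\zeta$ be a cutoff function equal to $1$ on $\{|x|\leq2\}$ and supported in $\{|x|<3\}$. Put
\[
\psi_\varepsilon=\zeta U_\varepsilon(|x|)+(1-\zeta)U_\varepsilon(3),\qquad\Gamma_\varepsilon=\{|t|=\psi_\varepsilon(x)\}.
\]
The hypersurface $\Gamma_\varepsilon$ is connected and embedded, and it meets the boundary orthogonally. As $\varepsilon\to0$, it converges to $\Sigma$ with multiplicity two and its curvature blows up. It is minimal except over $\{2\leq|x|\leq3\}$. There the mean curvature $H_\varepsilon$ of its upper half is $O(\varepsilon^{n-1})$ in every $C^j$ norm.

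Recall that a hypersurface with mean curvature $H$ and unit normal $\nu$ is minimal for $e^{2f}g$ exactly when $H+n\partial_\nu f=0$.

\subsection*{Infinite order}
Let $t_k=2^{-k}$ for large $k$. Let $\chi$ be supported in $(-1,1)$ and equal to $1$ on $[-1/2,1/2]$. Define
\[
f_k=-\chi\Big(\frac{4(t-t_k)}{t_k}\Big)\big((t-t_k)^2-\psi_\varepsilon^2\big)\frac{H_\varepsilon}{2n\psi_\varepsilon\sqrt{1+|\nabla\psi_\varepsilon|^2}}
\]
over $\{2\leq|x|\leq3\}$, and $f_k=0$ elsewhere. On this annulus $\psi_\varepsilon$ is comparable to $\varepsilon$ if $n\geq3$, and to $\varepsilon|\log\varepsilon|$ if $n=2$. So the last factor tends smoothly to zero as $\varepsilon\to0$.

Choose $\varepsilon=\varepsilon_k$ so that $\psi_\varepsilon<t_k/8$ and $\|f_k\|_{C^k}\leq2^{-k}$. The $f_k$ have disjoint supports, and $f=\sum f_k$ is smooth. The translate of $\Gamma_{\varepsilon_k}$ by $t_k$ satisfies $H+n\partial_\nu f=0$, so it is minimal for $e^{2f}g$. This metric is the product metric for small $t\leq0$. Hence $\Sigma$ is stable, and the slices with $t\leq0$ are minimal leaves of its foliation. So $\ord(\Sigma)=\infty$.

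\subsection*{Order $n$}
Let $n\in\{4,6\}$ and $c_n=\int_1^\infty(y^{2n-2}-1)^{-1/2}dy$. Then
\[
U_\varepsilon(r)=c_n\varepsilon-\varepsilon^{n-1}\int_r^\infty\frac{dy}{\sqrt{y^{2n-2}-\varepsilon^{2n-2}}}.
\]
Because $n$ is even, this formula extends $\psi_\varepsilon$ to a smooth odd function of $\varepsilon$ over $X\setminus\{|x|<1\}$. Its derivative at $\varepsilon=0$ is $c_n>0$. So the upper and lower halves of all the $\Gamma_\varepsilon$ are leaves of a single smooth foliation there.

Solve $n\partial_\nu f=-H$ along the normal trajectories of this foliation, with $f=0$ on $\{t=0\}$. For small $|t|$ the solution is supported over $\{3/2\leq|x|\leq4\}$. Extend it by zero and cut it off in $t$. In the metric $e^{2f}g$, every $\Gamma_\varepsilon$ with $\varepsilon$ small is minimal, and so is $\Sigma$.

By Lemma \ref{lem:stable}, $\Sigma$ is stable. Each $\Gamma_\varepsilon$ is connected and meets both sides of $\Sigma$, so it is thick. Lemmas \ref{lem:upper} and \ref{lem:lower} give $\max_{|s|\leq h}|\HH(s)|\geq ch^{n-1}$, so $\ord(\Sigma)\leq n$. Given the index bound below, Theorem \ref{thm:main} shows that $\ord(\Sigma)=n$.

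\subsection*{The index bound}
In both examples, cut the hypersurface along $\{|x|=1\}$. The index is at most the sum of the indices of the pieces, computed with no condition along the cuts. The two outer pieces converge smoothly, so their indices are bounded.

After scaling, the inner piece is the part $\{|x|\leq1/\varepsilon\}$ of the unit catenoid, on which $|A|^2\leq C|x|^{-2n}$. Cut it again along $\{|x|=R\}$. Let $u$ be a function on one of the two ends, with zero mean on $\{R\leq|x|\leq2R\}$. The Poincar\'e inequality on consecutive dyadic annuli gives
\[
\int|A|^2u^2\leq CR^{2-2n}\int|\nabla u|^2,
\]
uniformly in $\varepsilon$. For a large fixed $R$, each end therefore has index at most one. The remaining core does not depend on $\varepsilon$. Hence the index is bounded. \qed

\end{document}
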